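\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[a4paper,centering]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Om}{\Omega}
\newcommand{\om}{\omega}
\newcommand{\e}{\varepsilon}
\newcommand{\Hm}{\mathcal{H}^{N-1}}
\newcommand{\sm}{\setminus}
\newcommand{\V}{\mathcal{V}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\PP}{\mathcal{P}}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\fl}{fl}
\DeclareMathOperator{\dev}{dev}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title{Boundary regularity of optimal shapes for Robin eigenvalues}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the free boundary of the sets which minimize a function of the first $k$ Robin eigenvalues at prescribed measure, in any dimension $N\ge 2$. For every increasing cost, the single eigenvalue $\lambda_k$ included, a minimizer is a $C^\infty$ domain near almost every point of its reduced boundary. When the cost is strictly increasing in each eigenvalue, we describe the whole boundary, cracks included: outside a closed set of zero surface measure, it is locally one smooth graph or two ordered $C^{1,\gamma}$ graphs. The main tool is the level set argument by which Bucur, Giacomini and Nahon derive pointwise bounds at the boundary from an isoperimetric profile.
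\end{abstract}

\maketitle

\section{Introduction}

This paper is about the smoothness of the sets which minimize eigenvalues of the Robin Laplacian under a measure constraint. Given $\beta>0$ and a bounded Lipschitz open set $\Om\subset\R^N$, let $\lambda_1\le\lambda_2\le\dots$ be the eigenvalues of
\[
\begin{cases}
-\Delta u=\lambda u&\text{in }\Om,\\
\dfrac{\partial u}{\partial\nu}+\beta u=0&\text{on }\partial\Om.
\end{cases}
\]
We minimize a cost $F(\lambda_1,\dots,\lambda_k)$. The two examples to keep in mind are $\lambda_k$ and $\lambda_1+\dots+\lambda_k$.

To see what can be expected, suppose first that a minimizer is of class $C^2$, that its eigenvalues are simple and that $F$ is differentiable. With $\mu_i=\partial_iF$, and $H$ the mean curvature of $\partial\Om$, Hadamard's formula gives
\begin{equation}\label{formal}
\beta H\sum_i\mu_iu_i^2+\sum_i\mu_i\big(|\nabla u_i|^2-(\lambda_i+2\beta^2)u_i^2\big)=\text{constant}\quad\text{on }\partial\Om.
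\end{equation}
This is a prescribed mean curvature equation. Wherever the coefficient of $H$ is positive, elliptic regularity makes the boundary smooth.

None of these assumptions is available. Minimizers are obtained by a free discontinuity relaxation, and they may contain cracks. The eigenfunctions change sign, so the coefficient of $H$ could vanish. Finally, for $F=\lambda_k$ the optimal eigenvalue is expected to be multiple. The cost is then a maximum of several energies, and a perturbation which improves one eigenfunction may be useless because it harms another.

For $\lambda_1$ the minimizer is a ball \cite{Bos,Dan06}, and for $\lambda_2$ it consists of two equal balls \cite{Ken}. For larger $k$, computations indicate that it depends on $\beta$ \cite{AFK}. The regularity of optimal Robin domains is listed as an open question in the survey \cite{But}. Bucur and Giacomini \cite{BG19} proved that $\lambda_k$ has a minimizer in a relaxed sense. Nahon \cite{Nah} obtained open minimizers with Ahlfors regular boundary when $F$ is strictly increasing in each variable, and showed that minimizers of $\lambda_k$ satisfy $\lambda_{k-1}=\lambda_k$ for $N\ge3$. These works do not give any differentiability of the boundary for $k\ge3$.

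More is known for two neighbouring problems. The thermal insulation problem involves one positive function and one energy. There, Caffarelli and Kriventsov \cite{CK} and Kriventsov \cite{Kri} showed that the boundary consists of at most two $C^{1,\gamma}$ graphs near almost every point. For Dirichlet eigenvalues, the reduced boundary of optimal sets was shown to be regular in \cite{KL1,MTV} for strictly increasing costs, and in \cite{KL2} for degenerate ones such as $\lambda_k$.

We prove two results for the Robin spectrum, in every dimension. Theorem \ref{t.red} states that for any increasing cost, in particular for $\lambda_k$, every relaxed minimizer is a $C^\infty$ domain near almost every point of its reduced boundary. Theorem \ref{t.crack} states that for a strictly increasing cost the whole boundary is regular outside a closed set of zero $\Hm$-measure. For $F=\lambda_k$ we make no claim about cracks; see Section \ref{s.rem}.

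The key tool comes from Bucur, Giacomini and Nahon \cite{BGN}, who use it to prove that solutions of Robin problems are strictly positive at a non-smooth boundary (see \cite{BL,CK} for earlier arguments of this type). They add a cone to the solution and consider the integral $g(t)$ of the gradient over a sublevel set. By the coarea formula, $g'$ is the interior perimeter of that set. An isoperimetric profile then gives a differential inequality which forces low sublevel sets to be empty. We show that minimizers have a good profile, and we apply the argument three times: to control eigenfunctions pointwise near the boundary, to bound them from below, and to separate the two sides of a crack.

The other ingredient deals with multiplicity. A gain of perimeter helps only the eigenfunctions which do not vanish at the point considered. We spend that gain on removing some volume nearby, and this helps all of them.

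\section{Global properties of minimizers}

We fix $N\ge2$, $k\ge1$ and $\beta,m>0$, and refer to \cite{AFP} for $SBV$ functions and sets of finite perimeter. We write $\partial^*A$ for the reduced boundary of $A$ and $A^{(1)}$ for its points of density one. Sets are identified up to Lebesgue null sets, and rectifiable sets up to $\Hm$-null sets.

A \emph{domain} is a pair $(\Om,K)$, where $\Om$ has finite perimeter, $0<|\Om|<\infty$, and $K\supset\partial^*\Om$ is rectifiable with $\Hm(K)<\infty$. The part of $K$ where $\Om$ has density zero plays no role and is always discarded. The set $K\sm\partial^*\Om=K\cap\Om^{(1)}$ is the set of \emph{cracks}. If $f_\pm$ are the two traces of $f$ on $K$, we put
\[
S(f)=\int_K(f_++f_-)\,d\Hm,\qquad Q(v)=\int|\nabla v|^2dx+\beta S(v^2).
\]
Let $H(\Om,K)$ be the space of $v\in SBV(\R^N)$ which vanish outside $\Om$ and satisfy $J_v\subset K$ and $Q(v)<\infty$. This is a variant of the relaxation in \cite{BG19}. It includes the bounded open sets with rectifiable boundary of finite measure, with $K=\partial\Om$, and gives the usual Robin form on Lipschitz sets.

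The following facts are standard (compare \cite{Dan00,BG10}). The norm $Q^{1/2}$ controls the $BV$ norm and makes $H(\Om,K)$ a Hilbert space. If $|\Om|\le m$, the Sobolev inequality for $v^2\in BV$ gives $\|v\|^2_{2N/(N-1)}\le C(N,\beta,m)Q(v)$. Hence the embedding in $L^2$ is compact, and $Q$ has eigenvalues $0<c(N,\beta,m)\le\lambda_1\le\lambda_2\le\dots$, given by the min-max formula. By Moser's iteration, orthonormal eigenfunctions satisfy $\|u_i\|_\infty\le C(N,\beta,m,\lambda_i)$. A dilation of ratio $s$ multiplies each Rayleigh quotient by at most $s^{-1}$ if $s\ge1$, and by at most $s^{-2}$ if $s\le1$.

We consider the problem
\begin{equation}\label{P}
\min\{F(\lambda_1,\dots,\lambda_k):\ (\Om,K)\text{ a domain},\ |\Om|=m\},
\end{equation}
always under the first of the following assumptions on $F:(0,\infty)^k\to\R$.
\begin{itemize}
\item[(F1)] $F$ is continuous and nondecreasing in each variable, and it tends to $+\infty$ with its last variable. Moreover $F(\mu)<F(\lambda)$ whenever $\mu_i<\lambda_i$ for all $i$.
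\item[(F2)] On each compact box there is $c>0$ such that $ct\le F(\lambda+te_i)-F(\lambda)\le t/c$ for all $i$ and $t>0$.
\end{itemize}
The cost $\lambda_k$ satisfies (F1). The sum and the product of $\lambda_1,\dots,\lambda_k$ satisfy both.

We write $u=(u_1,\dots,u_k)$, $\V=\mathrm{span}(u_1,\dots,u_k)$, and $\Sp$ for the $L^2$ unit sphere of $\V$. Thus $v\in\Sp$ means $v=a\cdot u$ with $|a|=1$. As in \cite{BGN}, a set $\om\subset\Om$ of finite perimeter has an exterior and an interior perimeter,
\[
P^e(\om;D)=\int_{K\cap D}\big((1_\om)_++(1_\om)_-\big)d\Hm,\qquad P^i(\om)=\Hm(\partial^*\om\sm K),
\]
and $P^e(\om)=P^e(\om;\R^N)$. \emph{Removing $\om$} means passing to the domain $(\Om\sm\om,K\cup\partial^*\om)$ and to the functions $Tv=v1_{\Om\sm\om}$. If $\tilde Q$ is the new form, then
\begin{equation}\label{cut}
\tilde Q(Tv)-Q(v)=\beta\int_{\partial^*\om\sm K}v^2d\Hm-\beta S(v^21_\om)-\int_\om|\nabla v|^2dx .
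\end{equation}

\begin{theorem}\label{t.glob}
Problem \eqref{P} has a solution. For every solution there is $C_0$ such that
\begin{equation}\label{inner}
P^e(\om)\le P^i(\om)+C_0|\om|\qquad\text{for all }\om\subset\Om\text{ of finite perimeter}.
\end{equation}
Consequently there are $r_0\in(0,1]$ and $c,C>0$, depending only on $N$ and $C_0$, such that for $r\le r_0$ and $x\in\R^N$
\begin{gather}
|\om|^{\frac{N-1}N}+P^e(\om)\le CP^i(\om)\qquad\text{if }\om\subset\Om\cap B_r(x),\label{iso}\\
P^e(\Om;B_r(x))\le Cr^{N-1},\label{upper}\\
|\Om\cap B_r(x)|\ge cr^N\qquad\text{if }|\Om\cap B_{r/2}(x)|>0.\label{dens}
\end{gather}
\end{theorem}

The existence of relaxed minimizers is known from \cite{BG19,Nah}. We include a proof because our class is slightly different. What matters for the sequel is \eqref{iso}, which gives the same isoperimetric profile as a Lipschitz set has in \cite{BGN}. Inequality \eqref{inner} is in the spirit of the shape subsolutions of \cite{Buc}.

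\begin{proof}
\emph{Step 1: \eqref{inner} implies the other estimates.} The isoperimetric inequality gives $|\om|^{(N-1)/N}\le C_N(2P^i(\om)+C_0|\om|)$. The last term is absorbed if $r_0$ is small, and \eqref{iso} follows. For $\om=\Om\cap B_s(x)$ we have $P^i(\om)\le Cs^{N-1}$, which gives \eqref{upper}. For a.e.\ $s$ we also have $P^i(\om)=\frac d{ds}|\Om\cap B_s(x)|$, and an integration over $(r/2,r)$ gives \eqref{dens}.

\emph{Step 2: a surgery which lowers all Rayleigh quotients.} Let $(\Om,K)$ be any domain with $\lambda_k\le L$, and put $C_0=\beta+(L+1)/\beta$. For $A\subset\Om$ let
\[
\PP(A)=P^e(A)+P^i(A)=P(A)+2\Hm(K\cap A^{(1)}).
\]
This functional is lower semicontinuous in $L^1$. Indeed, given $A$ and $\e>0$, choose finitely many disjoint balls $B_j$ with $P(A;\partial B_j)=0$, each cut into two parts $B_j^\pm$ by a $C^1$ hypersurface $\Gamma_j$, such that $\Hm(K\triangle\bigcup_j\Gamma_j)<\e$. The functional
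\[
A'\mapsto P\Big(A';\R^N\sm\bigcup_j\overline B_j\Big)+\sum_{j,\pm}P(A'\cap B_j^\pm;B_j)
\]
is lower semicontinuous, is at most $\PP+2\e$, and is at least $\PP(A)-2\e$ at $A$.

Let $\Om'$ minimize $\PP(A)-C_0|A|$ among subsets of $\Om$, and let $\om=\Om\sm\Om'$. For $B\subset\om$, the comparison with $\Om'\cup B$ reads
\[
\Hm(\partial^*B\cap\partial^*\om\sm K)+C_0|B|\le P^e(B)+\Hm(\partial^*B\cap\om^{(1)}\sm K).
\]
Take $B=\om\cap\{v^2>t\}$ with $v\in\Sp$, and integrate in $t$. By the coarea formula,
\[
\int_{\partial^*\om\sm K}v^2d\Hm+C_0\int_\om v^2dx\le S(v^21_\om)+\int_\om|\nabla v^2|\,dx .
\]
Since $\beta|\nabla v^2|\le|\nabla v|^2+\beta^2v^2$, formula \eqref{cut} gives $\tilde Q(Tv)\le Q(v)-(L+1)\int_\om v^2$. As $Q(v)\le L$,
\[
\tilde Q(Tv)-Q(v)\|Tv\|_2^2\le-\int_\om v^2dx .
\]
So $Tv\ne0$, and its Rayleigh quotient is at most $Q(v)$. Removing $\om$ therefore increases none of $\lambda_1,\dots,\lambda_k$. The comparison of $\Om'$ with its subsets shows that the new domain satisfies \eqref{inner}.

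If $(\Om,K)$ solves \eqref{P}, then $|\om|=0$, since otherwise a dilation would lower all $k$ eigenvalues strictly. This proves \eqref{inner}.

\emph{Step 3: existence.} Along a minimizing sequence $\lambda_k$ is bounded. After Step 2 we have domains $(\Om_n,K_n)$ of measure at most $m$ which satisfy \eqref{inner} with a fixed $C_0$. In particular $\Hm(K_n)\le C_0m$. By \eqref{dens}, $\Om_n$ is covered by a bounded number of balls of radius $2r_0$. Translating the clusters of these balls separately, we may assume that all $\Om_n$ lie in one ball.

By Ambrosio's compactness theorem, along a subsequence $1_{\Om_n}\to1_\Om$ and $u^n_i\to u_i$ in $L^2$, with $u_i\in SBV$. Set $K=\partial^*\Om\cup\bigcup_iJ_{u_i}$. For a.e.\ $a\in\R^k$, the function $v=a\cdot u$ has $J_v=\bigcup_iJ_{u_i}$, so that $S(v^2)=\int_{J_v}(v_+^2+v_-^2)d\Hm$. This last functional is lower semicontinuous along sequences bounded in $L^\infty$, with gradients bounded in $L^2$ and jump sets of bounded measure (apply \cite{BG10} to the positive and negative parts). Hence $Q(a\cdot u)\le\sum_ia_i^2\lim_n\lambda_i^n$ for a.e.\ $a$, and by continuity for all $a$. Thus $\lambda_i\le\lim_n\lambda_i^n$, and a dilation of $(\Om,K)$ solves \eqref{P}.
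\end{proof}

From now on $(\Om,K)$ is a solution of \eqref{P}, and constants may depend on it. We reduce $r_0$ so that $|B_{r_0}|\,\|u\|_\infty^2\le\frac12$. A \emph{competitor} is a domain $(\tilde\Om,\tilde K)$ together with a linear map $T:\V\to H(\tilde\Om,\tilde K)$ such that $\frac12\le\|Tv\|_2^2\le2$ on $\Sp$. We associate with it
\[
\D(v)=\tilde Q(Tv)-Q(v)\|Tv\|_2^2,\qquad v\in\Sp .
\]
Modifications made in disjoint balls give additive contributions to $\D$. Let $\Lambda=\lambda_1/(2Nm)$.

\begin{lemma}\label{l.comp}
Every competitor has the following properties.
\begin{itemize}
\item[(a)] If $|\tilde\Om|<m$, then $\max_\Sp\D\ge\Lambda(m-|\tilde\Om|)$.
\item[(b)] Assume (F2). Let $e>0$ and let $G$ be a nonnegative quadratic form on $\V$. If $\D\le e-G$ on $\Sp$ and $|\tilde\Om|\le m+e$, then $\min\{\tr G,\lambda_1\}\le Ce$.
\end{itemize}
\end{lemma}

\begin{proof}
The Rayleigh quotient of $Tv$ is $Q(v)+\D(v)/\|Tv\|_2^2$. Dilate $\tilde\Om$ to measure $m$, and call $R(v)$ the resulting quotient.

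(a) Put $s=(m-|\tilde\Om|)/(Nm)$. The dilation multiplies quotients by at most $1-s$. If the conclusion fails, then $R(v)<(Q(v)+\lambda_1s)(1-s)<Q(v)$ on $\Sp$. By the min-max formula all $k$ eigenvalues decrease strictly, contrary to (F1).

(b) Replacing $G$ by a smaller multiple, we may assume $\tr G\le\lambda_1$. We may also assume $e\le1$. Then $R\le Q-G/2+Ce$ on $\Sp$. The eigenvalues $\mu_i$ of $Q-G/2$ on $\V$ satisfy $\lambda_1/2\le\mu_i\le\lambda_i$ and $\sum_i(\lambda_i-\mu_i)=\frac12\tr G$. By minimality and (F2),
\[
F(\lambda)\le F(\mu_1+Ce,\dots,\mu_k+Ce)\le F(\lambda)-c\tr G+C'e .\qedhere
\]
\end{proof}

\section{Local boundary behavior}

This section gives a criterion for regularity near a point. All balls have radius at most $r_0$. A set $E\subset\Om$ is a \emph{phase} in a ball $D$ if it has finite perimeter in $D$ and $\partial^*E\cap D\subset K$. For instance, $\Om$ is a phase in every ball. A phase satisfies
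\[
P^e(E;D)=P(E;D)+2\Hm(K\cap E^{(1)}\cap D).
\]
If $\varphi$ is Lipschitz, or is a Lipschitz function of $x$ and $u$, and has compact support in $D$, then $\varphi1_E$ is a test function for the eigenvalue equations. By \eqref{upper} and the boundedness of $u$, these equations give for $v\in\Sp$
\begin{equation}\label{eq}
\Big|\int_E\nabla v\cdot\nabla\varphi\,dx\Big|\le C\Big(\int_E|\varphi|\,dx+S(|\varphi|1_E)\Big)\le Cr^{N-1}\|\varphi1_E\|_\infty,
\end{equation}
where $r$ is the radius of $D$.

For a phase $E$ in $B_r(x)$ we define its oscillation, its flatness and its deviation from minimality:
\begin{align*}
\osc(E,x,r)&=r+\text{diameter of the essential range of $u$ on }E\cap B_r(x),\\
\fl(E,x,r)&=r^{-N}\inf\{|(E\triangle\Pi)\cap B_r(x)|:\ \Pi\text{ a half-space}\},\\
\dev(E,x,r)&=r^{1-N}\sup\{P^e(E;B_r(x))-P(A;B_r(x)):\ A\triangle E\Subset B_r(x)\}.
\end{align*}
The empty set has diameter $0$, and $\Pi$ may contain or miss the ball. Taking $A=E$ shows that $\dev$ controls the cracks inside $E$. Taking $\varphi=\eta^2(v-\mathrm{const})$ in \eqref{eq}, with $\eta$ a cutoff function, gives the Caccioppoli inequality
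\begin{equation}\label{cacc}
\int_{E\cap B_{3r/4}(x)}|\nabla v|^2dx\le Cr^{N-2}\osc(E,x,r)^2,\qquad v\in\Sp .
\end{equation}
We call $x_0$ \emph{flat for $E$} if $\fl(E,x_0,r)+\dev(E,x_0,r)\to0$ as $r\to0$.

\begin{theorem}\label{t.loc}
Let $E_1,\dots,E_p$ be phases which partition $\Om$ in a ball $D$ centered at $x_0$. Assume that $x_0$ is flat for each of them.
\begin{itemize}
\item[(i)] For every $\alpha<1$, $\osc(E_j,x_0,r)=o(r^\alpha)$.
\item[(ii)] Assume moreover that there is $C$ such that, for all $B_r(x)\subset D$ and all $j$,
\begin{equation}\label{AM}
\dev(E_j,x,r/2)\le\frac Cr\max_i\osc(E_i,x,r)^2 .
\end{equation}
Let $0<\gamma<\frac12$. Then $K=\bigcup_j\partial^*E_j$ near $x_0$. If $x_0\in\partial^*E_j$, then $E_j$ is a $C^{1,\gamma}$ subgraph near $x_0$. If $P(E_j;B_r(x_0))=o(r^{N-1})$, then $E_j$ has no boundary near $x_0$.
\end{itemize}
\end{theorem}

\begin{remark}\label{r.flat}
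Let $\kappa$ be the measure of the unit ball of $\R^{N-1}$. Suppose that the blow-ups of a phase $E$ at $x_0$ converge to a half-space bounded by a hyperplane through the origin, and that $P^e(E;B_r(x_0))\le(\kappa+o(1))r^{N-1}$. Then $x_0\in\partial^*E$, and $x_0$ is flat for $E$. Indeed, by lower semicontinuity the blow-ups converge strictly in $BV(B_1)$, so $r^{1-N}D1_E(B_r(x_0))$ tends to a vector of length $\kappa$. Moreover $P(A;B_r(x_0))\ge|D1_E(B_r(x_0))|$ whenever $A\triangle E\Subset B_r(x_0)$.
\end{remark}

The proof of the theorem needs two lemmas. The first is the level set argument of \cite{BGN}. It combines the cone used there for the local result with the differential inequality used there for Lipschitz sets.

\begin{lemma}\label{l.level}
For every $M>0$ there is $\e_M>0$ with the following property. Let $E$ be a phase in $B_r(x)$ and $\delta>0$. Let $f\ge0$ be a bounded function on $E\cap B_r(x)$ such that $f1_E\in SBV(B_r(x))$ jumps only on $K$. Set
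\[
\om_t=\Big\{y\in E\cap B_r(x):\ f(y)+\frac\delta r|y-x|<t\Big\},
\]
and assume that
\begin{equation}\label{hyp}
\int_{\om_t}|\nabla f|^2dy\le M\frac{\delta^2}rP^i(\om_t)\qquad\text{for a.e.\ }t\in(0,\delta).
\end{equation}
If $|E\cap B_r(x)\cap\{f<\delta\}|\le\e_Mr^N$, then $f\ge\delta/4$ a.e.\ in $E\cap B_{r/4}(x)$.
\end{lemma}

\begin{proof}
We scale to $r=\delta=1$, which leaves \eqref{iso} unchanged. Let $h=f+|\cdot-x|$ and $g(t)=\int_{\om_t}|\nabla h|\,dy$. For $t<1$ the set $\om_t$ is compactly contained in the ball, and $E$ is a phase. The coarea formula therefore gives $g(t)=\int_0^tP^i(\om_s)\,ds$. By \eqref{iso} we have $|\om_t|\le CP^i(\om_t)$, so \eqref{hyp} and H\"older's inequality yield
\[
g(t)^2\le C|\om_t|\,g'(t).
\]
We use this in two ways. Since $|\om_t|\le\e_M$, integrating $g'/g^2$ over $(\frac34,1)$ gives $g(\frac34)\le4C\e_M$. On the other hand, \eqref{iso} gives $|\om_t|\le C(g')^{N/(N-1)}$, so that
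\[
g'\ge c\,g^{\frac{2N-2}{2N-1}} .
\]
The reciprocal of this profile is summable at the origin. Hence $g(\frac12)>0$ would imply $g(\frac34)\ge c'>0$, which is impossible if $\e_M$ is small. So $P^i(\om_t)=0$ for a.e.\ $t<\frac12$, and $|\om_{1/2}|=0$ by \eqref{iso}.
\end{proof}

Here is a first application. There is $\e_1>0$ such that, if $v\in\Sp$, $\delta\ge r$ and $v\le\ell$ in $E\cap B_r(x)$, then
\begin{equation}\label{drop}
|E\cap B_r(x)\cap\{v>\ell-\delta\}|\le\e_1r^N\ \Longrightarrow\ v\le\ell-\frac\delta4\ \text{ in }E\cap B_{r/4}(x).
\end{equation}
Indeed, take $f=\ell-v$ and $\varphi=(t-f-\frac\delta r|\cdot-x|)^+$. Then $0\le\varphi1_E\le\delta1_{\om_t}$. The first inequality in \eqref{eq}, Young's inequality and \eqref{iso} give
\[
\int_{\om_t}|\nabla v|^2dy\le\frac{\delta^2}{r^2}|\om_t|+C\delta\big(|\om_t|+P^e(\om_t)\big)\le C\frac{\delta^2}rP^i(\om_t),
\]
which is \eqref{hyp}.

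The second lemma is proved by compactness, in the manner of \cite{DCL}.

\begin{lemma}\label{l.decay}
There is $\e_0=\e_0(N)>0$ with the following property. For each $\alpha\in(0,1)$ there are $\theta\in(0,\frac18)$ and $\eta,r_1>0$ such that, if $E$ is a phase in $B_r(x)$ with $r\le r_1$, if $b\ge r^\alpha$, and if
\[
\fl(E,x,r)\le\e_0,\qquad\dev(E,x,r/2)\le\eta,\qquad\osc(E,x,r)\le b,
\]
then $\fl(E,x,\theta r)\le\e_0$ and $\osc(E,x,\theta r)\le\theta^\alpha b$.
\end{lemma}

\begin{proof}
We choose $\e_0$ by De Giorgi's regularity theorem \cite{Giu}, as follows. If $E_\infty$ minimizes the perimeter in $B_{1/2}$ and $\fl(E_\infty,0,1)\le\e_0$, then in $B_{1/4}$ the set $E_\infty$ is a subgraph, possibly empty or full, of a function whose first three derivatives are bounded by $1$. Consequently there is $C_N$ such that, for small $\theta$:
\begin{itemize}
\item $\fl(E_\infty,0,\theta)\le C_N\theta$;
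\item if $|w|\le1$ is harmonic in $E_\infty\cap B_{1/4}$ with zero Neumann data on $\partial E_\infty$, then the oscillation of $w$ in $E_\infty\cap B_{2\theta}$ is at most $C_N\theta$.
\end{itemize}
We fix $\theta$ so small that $C_N\theta<\min\{\e_0,\theta^\alpha\}$.

Suppose that the statement fails along a sequence with $r_n\to0$ and $\eta_n\to0$. Rescale $B_{r_n}(x_n)$ to $B_1$, and call $E_n$ the rescaled phases. By \eqref{upper}, a subsequence converges in $L^1(B_1)$ to a set $E_\infty$ with $\fl(E_\infty,0,1)\le\e_0$. Since $\eta_n\to0$, the measure of the cracks of $E_n$ in $B_{1/2}$ tends to zero. For the same reason, the usual cut-and-paste argument shows that $E_\infty$ minimizes the perimeter in $B_{1/2}$, and that the perimeter measures converge weakly there. In particular $\fl(E_n,0,\theta)<\e_0$ for large $n$, so it is the oscillation estimate which fails.

Choose $v_n\in\Sp$ with maximal oscillation on the original phase in $B_{\theta r_n}(x_n)$, and $c_n$ in its essential range there. Put
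\[
w_n(y)=\frac{v_n(x_n+r_ny)-c_n}{b_n}\,1_{E_n}(y),\qquad|w_n|\le1\ \text{ in }B_1 .
\]
By \eqref{cacc}, \eqref{upper} and Ambrosio's theorem, we may assume that $w_n\to w$ in $L^1(B_{1/2})$ and $\nabla w_n\rightharpoonup\nabla w$ in $L^2(B_{1/2})$. On compact subsets of the interior of $E_\infty\cap B_{1/4}$, the measure of $J_{w_n}$ tends to zero. Hence $w\in H^1(E_\infty\cap B_{1/4})$. For $\varphi\in C_c^\infty(B_{1/4})$, inequality \eqref{eq} gives
\[
\Big|\int\nabla w_n\cdot\nabla\varphi\,dy\Big|\le C\frac{r_n}{b_n}\|\varphi\|_\infty\to0 .
\]
So $w$ solves the Neumann problem, and its oscillation in $E_\infty\cap B_{2\theta}$ is at most $C_N\theta$.

It remains to transfer this bound to $w_n$ pointwise. Let $s$ be the supremum of $w$ on $E_\infty\cap B_{2\theta}$, with $s=0$ if this set is empty. Let
\[
\ell(\rho)=\limsup_n\ \operatorname*{ess\,sup}_{E_n\cap B_\rho}w_n .
\]
Fix $\theta\le\rho'<\rho\le2\theta$ and $\ell>\max\{\ell(\rho),s\}$, and put $\delta=(\ell-s)/2$. The measure of $E_n\cap B_{2\theta}\cap\{w_n>\ell-\delta\}$ tends to zero, and $\delta b_n\ge r_n$ for large $n$. We may thus apply \eqref{drop}, in the original variables, to all the balls which correspond to $B_{\rho-\rho'}(y)$ with $y\in B_{\rho'}$. This gives $\ell(\rho')\le\ell-(\ell-s)/8$, and therefore
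\[
(\ell(\rho')-s)^+\le\tfrac78(\ell(\rho)-s)^+ .
\]
Using arbitrarily many intermediate radii, we get $\ell(\theta)\le s$. The same applies to $-w_n$. Hence the oscillation of $w_n$ on $E_n\cap B_\theta$ is at most $C_N\theta+o(1)$. Since $C_N\theta<\theta^\alpha$ and $r_n/b_n\to0$, this is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t.loc}]
At $x_0$, the assumptions of Lemma \ref{l.decay} on $\fl$ and $\dev$ hold at all small scales. By iteration $\osc(E_j,x_0,r)=O(r^\alpha)$ for every $\alpha<1$, which proves (i).

For (ii), let $\alpha=\gamma+\frac12$. Choose $\rho\le r_1$ so small that $B_{2\rho}(x_0)\subset D$ and, for all $j$,
\[
\osc(E_j,x_0,2\rho)\le\rho^\alpha,\qquad\fl(E_j,x_0,2\rho)\le2^{-N}\e_0,\qquad C\rho^{2\alpha-1}\le\eta,
\]
where $C$ is the constant in \eqref{AM}. Let $x\in B_\rho(x_0)$. The inequalities
\[
\osc(E_j,x,r)\le r^\alpha,\qquad\fl(E_j,x,r)\le\e_0\qquad(j=1,\dots,p)
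\]
hold for $r=\rho$. If they hold for some $r\le\rho$, then \eqref{AM} gives $\dev(E_j,x,r/2)\le\eta$, and by Lemma \ref{l.decay} they hold for $\theta r$. Thus $\osc(E_j,x,r)\le Cr^\alpha$ for all $r\le\rho$. Using \eqref{AM} once more,
\begin{equation}\label{tam}
\dev(E_j,x,r)\le Cr^{2\gamma}\qquad\text{for }x\in B_\rho(x_0),\ r\le\rho/2 .
\end{equation}
The rectifiable set $K\cap E_j^{(1)}$ therefore has density zero at every point of $B_\rho(x_0)$, so it is null there. This gives $K=\bigcup_j\partial^*E_j$ near $x_0$.

We conclude by Tamanini's theorem \cite{Tam}. It concerns sets $E$ such that $P(E;B_r)\le P(A;B_r)+Cr^{N-1+2\gamma}$ for all small balls $B_r$ in an open set and all $A$ with $A\triangle E\Subset B_r$. Such a set is a $C^{1,\gamma}$ subgraph near each point of $\partial^*E$, and its perimeter has positive lower density at each point of its support. By \eqref{tam}, this applies to every $E_j$.
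\end{proof}

\section{Analysis of the reduced boundary}

In this section we assume only (F1), so the result covers $F=\lambda_k$, whatever the multiplicity of the eigenvalue.

\begin{theorem}\label{t.red}
Let $(\Om,K)$ be a solution of \eqref{P}. Let $x_0\in\partial^*\Om$ be a point where $K$ has density one; this is the case for $\Hm$-a.e.\ point of $\partial^*\Om$. Then, in a neighbourhood of $x_0$, the set $\Om$ is the subgraph of a $C^\infty$ function, $K$ is its graph, and $u_1,\dots,u_k$ are smooth up to the boundary.
\end{theorem}

We have to verify \eqref{AM}. The next lemma turns a deviation from minimality into a competitor, and we state it for two phases for later use. The passage from an oscillation bound to almost minimality of the perimeter is familiar from optimal design \cite{AB}.

\begin{lemma}\label{l.compet}
Let $E_1,\dots,E_p$, with $p\in\{1,2\}$, be phases which partition $\Om$ in $B_r(x)$ and have positive measure there. Put
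\[
g_j=(r/2)^{N-1}\dev(E_j,x,r/2),\qquad e=r^{N-2}\max_j\osc(E_j,x,r)^2 .
\]
Let $z_j\in\R^k$ belong to the essential range of $u$ on $E_j\cap B_r(x)$, and write $\bar v_j=a\cdot z_j$ for $v=a\cdot u$. There is a competitor, obtained by a modification in $B_r(x)$, such that
\[
\D(v)\le Ce-\beta\sum_jg_j\bar v_j^{\,2}\qquad\text{for all }v\in\Sp .
\]
\end{lemma}

Note that $e\ge r^N$, that $g_j\le Cr^{N-1}$ by \eqref{upper}, and that \eqref{AM} amounts to $g_j\le Ce$. A phase of zero measure in $B_r(x)$ has $g_j=0$ and can be ignored.

\begin{proof}
Let $B=B_{r/2}(x)$. Choose sets $A_j$ with $A_j\triangle E_j\Subset B$ which attain the supremum defining $g_j$ up to $r^N$. If $p=2$, replace them by $A_1\sm A_2$ and $A_2\sm A_1$. These sets are admissible and disjoint, and the sum of the perimeters does not increase. In all cases
\[
P^e(E_j;B)-P(A_j;B)\ge g_j-2r^N .
\]
In $B$, replace $\Om$ by $\bigcup_jA_j$ and $K$ by $\bigcup_j\partial^*A_j$. Let $\zeta\in C_c^\infty(B_{3r/4}(x))$ satisfy $0\le\zeta\le1$, $\zeta=1$ near $\overline B$ and $|\nabla\zeta|\le C/r$. Define
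\[
Tv=\bar v_j\ \text{ on }A_j\cap B,\qquad Tv=\zeta\bar v_j+(1-\zeta)v\ \text{ on }E_j\cap B_r(x)\sm B,
\]
and $Tv=v$ outside $B_r(x)$.

By \eqref{cacc}, the Dirichlet energy increases by at most $Ce$. The squared $L^2$ norm changes by at most $Cr^N\le Ce$. On the sides of $K\cap B_r(x)$ which belong to $E_j$, the traces of $v$ differ from $\bar v_j$ by at most $\osc(E_j,x,r)$. Outside $B$ the same is true of $Tv$. By \eqref{upper}, the surface term therefore changes by
\[
\beta\sum_j\bar v_j^{\,2}\big(P(A_j;B)-P^e(E_j;B)\big)
\]
up to an error $Cr^{N-1}\max_j\osc(E_j,x,r)\le Ce$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t.red}]
Since $K$ and $\partial^*\Om$ both have density one at $x_0$, the cracks have density zero there. By Remark \ref{r.flat}, $x_0$ is flat for $\Om$. We take $x_0=0$, with outer normal $e_N$.

\emph{Step 1: removing volume at a controlled cost.} For small $\rho$, let $y=\rho(\frac12e_1+\frac18e_N)$. Then $B_{\rho/4}(y)\subset B_\rho\sm B_{\rho/4}$. The blow-up of $\Om$ and \eqref{dens} give
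\[
|\Om\cap B_{\rho/16}(y)|=0,\qquad|\Om\cap B_{\rho/4}(y)|\ge c\rho^N .
\]
So for each $\tau\in(0,c\rho^N)$ there is $s<\rho/4$ such that $\om=\Om\cap B_s(y)$ has measure $\tau$. The unit vector field $X(z)=(z-y)/|z-y|$ satisfies $\dv X\le16(N-1)/\rho$ on $\om$, and it is the outer normal of $\om$ on $\partial^*\om\sm K$. The divergence theorem for $v^21_\om X$ gives
\[
\int_{\partial^*\om\sm K}v^2d\Hm\le S(v^21_\om)+\int_\om|\nabla v^2|\,dx+\frac{16(N-1)}\rho\int_\om v^2dx .
\]
By \eqref{cut}, removing $\om$ contributes at most $\frac C\rho\int_\om v^2$ to $\D(v)$. If $\bar v$ lies in the essential range of $v$ on $\Om\cap B_\rho$, this is at most
\[
\frac{C_1}\rho\,\tau\big(\bar v^2+\osc(\Om,0,\rho)^2\big),
\]
with $C_1$ independent of $\rho$. By Theorem \ref{t.loc}(i), we can now fix $\rho$ such that $C_1\osc(\Om,0,\rho)^2\le\Lambda\rho/4$.

\emph{Step 2: trading perimeter for volume.} Let $B_r(x)\subset B_{c'\rho}$, with $c'<\frac14$ small. Let $g$, $e$ and $\bar v$ be as in Lemma \ref{l.compet} for the single phase $\Om$, and assume $g>0$. Set
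\[
\tau=\beta\rho g/C_1 .
\]
Since $g\le Cr^{N-1}$, we have $\tau<c\rho^N$ if $c'$ is small. We make the modification of Lemma \ref{l.compet} and, at the same time, remove the set $\om$ of Step 1. The two terms in $\bar v^2$ cancel, so
\[
\D(v)\le Ce+\frac\Lambda4\tau\qquad\text{for all }v\in\Sp .
\]
If $\tau\ge2|B_r|$, the measure has decreased by at least $\tau/2$, and Lemma \ref{l.comp}(a) gives $\tau\le Ce$. Otherwise $\tau\le Cr^N\le Ce$. Hence $g\le Ce/\rho$, which is \eqref{AM} in $B_{c'\rho}$. By Theorem \ref{t.loc}(ii), near the origin $\Om=\{x_N<f(x')\}$ with $f\in C^{1,\gamma}$, and $K$ is the graph of $f$.

\emph{Step 3: an optimality condition.} We use a separation argument to deal with multiplicity, as in \cite{Bog}. By Schauder theory for the Robin problem \cite{Lie}, the $u_i$ are $C^{1,\gamma}$ up to the graph. Extend them across it as $C^1$ functions. For $\phi\in C_c^\infty(\R^{N-1})$ supported near $0$, replace $f$ by $f+t\phi$, restrict the extended functions to the new set, and dilate to measure $m$. Uniformly for $v\in\Sp$, the new Rayleigh quotient is $Q(v)+tA_\phi(v)+o(t)$, where
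\[
A_\phi(v)=\int\Big(\beta v^2\frac{\nabla f\cdot\nabla\phi}{\sqrt{1+|\nabla f|^2}}+Z_v\,\phi\Big)dx' .
\]
Here $v$ and its derivatives are evaluated at $(x',f(x'))$, and
\[
Z_v=|\nabla v|^2-Q(v)v^2+2\beta v\,\partial_Nv\sqrt{1+|\nabla f|^2}+\frac{2\|\nabla v\|_2^2+\beta S(v^2)}{Nm}.
\]
By (F1), no $A_\phi$ is negative on all of $\Sp$. The $A_\phi$ thus form a linear subspace of $C(\Sp)$ which misses the open cone of negative functions. By the Hahn--Banach theorem, some probability measure $\mu$ on $\Sp$ annihilates them all. With $W=\int v^2d\mu$ and $Z=\int Z_v\,d\mu$, we obtain a weak version of \eqref{formal}:
\begin{equation}\label{EL}
\dv\Big(\beta W\frac{\nabla f}{\sqrt{1+|\nabla f|^2}}\Big)=Z .
\end{equation}

\emph{Step 4: smoothness.} We claim that $W(0)>0$. Otherwise $v(0)=0$ for $\mu$-a.e.\ $v$. Then $W(x')\le C|x'|^2$, while $Z$ is continuous and $Z(0)\ge\lambda_1/(Nm)$. Testing \eqref{EL} with $\phi(x'/s)$, for a fixed nonzero $\phi\ge0$, gives $cs^{N-1}\le Cs^N$. This is false for small $s$.

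So $W>0$ near the origin. Suppose that $f\in C^{j,\gamma}$ with $j\ge1$. Then $u$ and $W$ are of class $C^{j,\gamma}$, and $Z$ is of class $C^{j-1,\gamma}$. By \eqref{EL}, the mean curvature of the graph is of class $C^{j-1,\gamma}$, so $f\in C^{j+1,\gamma}$. The theorem follows by induction.
\end{proof}

\section{Analysis of cracks}

We now assume (F2) as well, and describe the whole boundary.

\begin{theorem}\label{t.crack}
Assume (F1) and (F2), let $(\Om,K)$ be a solution of \eqref{P}, and let $0<\gamma<\frac12$. Up to null sets, $\Om$ is open and $K=\partial\Om$. There is a closed set $\Sigma\subset\partial\Om$ with $\Hm(\Sigma)=0$ such that, near each point of $\partial\Om\sm\Sigma$ and in suitable coordinates, one of the following holds:
\begin{itemize}
\item[(i)] $\Om=\{x_N<f(x')\}$, with $f\in C^\infty$;
\item[(ii)] $\Om=\{x_N<f_1(x')\}\cup\{x_N>f_2(x')\}$, with $f_1\le f_2$ of class $C^{1,\gamma}$.
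\end{itemize}
\end{theorem}

In particular, the solutions of \eqref{P} are exactly the minimizers among bounded open sets with rectifiable boundary of finite measure. Openness, and the lower bound in the next lemma, are due to Nahon \cite{Nah}. Here they come with little extra work.

\begin{lemma}\label{l.pos}
Assume (F2). If $\om\subset\Om$ has finite perimeter and lies in a ball of radius $r_0$, then
\begin{equation}\label{Y}
\int_\om|\nabla u|^2dx\le C\|u\|^2_{L^\infty(\om)}P^i(\om).
\end{equation}
Moreover $|u|\ge c>0$ a.e.\ in $\Om$.
\end{lemma}

\begin{proof}
By \eqref{cut}, the removal of a set $\om$ gives
\begin{equation}\label{rem}
\D(v)\le\|u\|^2_{L^\infty(\om)}\big(\beta P^i(\om)+\lambda_k|\om|\big)-\int_\om|\nabla v|^2dx .
\end{equation}
Apply Lemma \ref{l.comp}(b) with $G(v)=\int_\om|\nabla v|^2$, whose trace is at most $\sum_i\lambda_i$. Together with \eqref{iso}, this gives \eqref{Y}.

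Let $U_t=\Om\cap\{|u|<t\}$. For a.e.\ small $t$, the removal of $U_t$ is a competitor. By \eqref{rem} and Lemma \ref{l.comp}(a),
\[
\Lambda|U_t|\le t^2\big(\beta P^i(U_t)+\lambda_km\big).
\]
By the coarea formula, $t\mapsto P^i(U_t)$ is integrable, so $|U_t|\to0$ as $t\to0$. We apply Lemma \ref{l.level} in an arbitrary ball of radius $r_0$, with $E=\Om$ and $f=|u|$. By \eqref{Y}, condition \eqref{hyp} holds with $M$ independent of $\delta$. Choosing $\delta$ with $|U_\delta|\le\e_Mr_0^N$, we get $|u|\ge\delta/4$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t.crack}]
\emph{Step 1: \eqref{AM} holds for every partition into one or two phases.} Apply Lemma \ref{l.comp}(b) to the competitor of Lemma \ref{l.compet}, with $G(v)=\beta\sum_jg_j\bar v_j^{\,2}$. The measure increases by at most $|B_r|\le Ce$. The trace of $G$ is $\beta\sum_jg_j|z_j|^2$. It is bounded above by a constant, and below by $c\sum_jg_j$ thanks to Lemma \ref{l.pos}. Hence $g_j\le Ce$.

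\emph{Step 2: $K$ is essentially closed.} Suppose that $\Hm(K\cap B_r(x_0))=o(r^{N-1})$. By the relative isoperimetric inequality, $x_0$ is flat for $\Om$. By Theorem \ref{t.loc}(ii), $K$ is null near $x_0$.

This applies to $\Hm$-a.e.\ point outside $K$, so $K$ coincides up to a null set with the support of the measure $\Hm\llcorner K$. We replace $K$ by this closed set. Then $\Om$ is equivalent to a union of components of $\R^N\sm K$. It is therefore open, it is bounded by \eqref{dens}, and its boundary is $K$.

\emph{Step 3: separating the two sides of a crack.} Let $K_0$ be the part of $K\cap\Om^{(1)}$ where no $u_i$ jumps. Deleting $K_0$ from $K$ gives $\D(v)=-2\beta\int_{K_0}v^2d\Hm$. Lemma \ref{l.comp}(b), with $e\to0$, and Lemma \ref{l.pos} show that $K_0$ is null. Hence, at $\Hm$-a.e.\ point $x_0$ of the cracks, $K$ has density one and some $u_i$ has a jump, with traces $a_1>a_2$.

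Put $a=(a_1+a_2)/2$, $f=|u_i-a|$ and $\delta=(a_1-a_2)/4$. The set $\{f<\delta\}$ has density zero at $x_0$. By \eqref{Y}, condition \eqref{hyp} holds with $E=\Om$ and $M=1$ as soon as $r$ is small. By Lemma \ref{l.level}, there is a ball $D$ centered at $x_0$ such that
\[
|u_i-a|\ge\delta/4\qquad\text{a.e.\ in }\Om\cap D .
\]
Let $E_1=\Om\cap\{u_i>a\}$ and $E_2=\Om\sm E_1$. In $D$, each $1_{E_j}$ is the product of $1_\Om$ with a Lipschitz function of $u_i$, so it jumps only on $K$. Thus $E_1$ and $E_2$ are phases in $D$.

\emph{Step 4: conclusion.} The blow-ups of $E_1$ and $E_2$ at $x_0$ are complementary half-spaces, and
\[
P^e(E_1;B_r(x_0))+P^e(E_2;B_r(x_0))\le2\Hm(K\cap B_r(x_0))=(2\kappa+o(1))r^{N-1}.
\]
By lower semicontinuity each term on the left is at least $(\kappa-o(1))r^{N-1}$, so each is equal to $(\kappa+o(1))r^{N-1}$. By Remark \ref{r.flat}, $x_0$ is flat for both phases and belongs to both reduced boundaries, with opposite normals. Step 1 and Theorem \ref{t.loc}(ii) then give description (ii) near $x_0$.

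By Theorem \ref{t.red}, description (i) holds near almost every point of $\partial^*\Om$. The points near which (i) or (ii) holds form a relatively open subset of $\partial\Om$, and we let $\Sigma$ be its complement.
\end{proof}

\section{Further remarks}\label{s.rem}

\noindent{\bf Cracks for a single eigenvalue.} For $F=\lambda_k$, our description is incomplete. Theorem \ref{t.red} excludes cracks near almost every point of the reduced boundary, but it says nothing about the cracks themselves, and we do not claim that $K$ is closed. The exchange of perimeter for volume needs an exterior ball, and the separation of the two sides of a crack needs \eqref{Y}, which we derived from (F2). Closing a small hole in a crack helps only the eigenfunctions which jump there, and it adds surface energy to all the others.

\medskip
\noindent{\bf The singular set.} We prove only that $\Sigma$ is closed and $\Hm$-negligible, and give no better bound on its dimension. The restriction $\gamma<\frac12$ comes from \eqref{AM}, and we do not claim that it is optimal. Where $f_1<f_2$, both graphs are smooth by Theorem \ref{t.red}.

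\end{document}
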